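\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem*{assumption}{Assumption}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Div}{Div}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\KK}{\mathbb{K}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
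\newcommand{\cW}{\mathcal{W}}

\title{An entropy gap in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37F80, 14J50, 14E07, 14C20, 11R06}
\keywords{dynamical degree, entropy, Lehmer's number, Seshadri constant}

\begin{document}

\begin{abstract}
By a theorem of McMullen, a positive entropy of a surface automorphism is at least the logarithm of Lehmer's number.
We prove that there is a gap in every dimension: a positive entropy of an automorphism of a complex projective $n$-fold is at least $\exp(-An^4)$, with $A$ an absolute constant.
The same bound holds for the logarithm of the first dynamical degree of any dominant rational self-map of a non-uniruled variety, unless this degree is $1$.
The proof uses Seshadri constants, invariant theory and the Frobenius morphism.
It needs neither abundance nor any boundedness theorem for Fano or Calabi--Yau varieties.
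\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a complex projective variety of dimension $n$ with an ample divisor $H$. The dynamical degrees of a dominant rational map $f\colon X\dashrightarrow X$ are the growth rates
\[\lambda_i(f)=\lim_{m\to\infty}\bigl((f^{m*}H)^i\cdot H^{n-i}\bigr)^{1/m},\]
where the intersection is taken on the graph of $f^m$. They form a log-concave sequence, and we write $\lambda(f)=\lambda_1(f)$. For a morphism of a smooth variety the topological entropy is $h(f)=\max_i\log\lambda_i(f)$ \cite{gromov,yomdin}.

The dynamical degree of a surface automorphism is $1$, a quadratic unit or a Salem number. It is not known whether Salem numbers accumulate at $1$. For those that occur on surfaces the question is settled.

\begin{theorem}\cite{mcmullen}
An automorphism $f$ of a compact complex surface has $h(f)=0$ or $h(f)\geq\log\lambda_L$, where $\lambda_L=1.17628\ldots$ is Lehmer's number.
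\end{theorem}

The bound is attained on rational surfaces and on K3 surfaces, and Brandhorst and Elkies \cite{brandhorst-elkies} found equations for a K3 example. It holds for dynamical degrees of birational maps of surfaces as well \cite{blanc-cantat}. The proofs go through the classification of surfaces: either $b_2\leq 22$ on a minimal model, or the map acts through a Weyl group. Neither argument is available in higher dimension.

Xie asked whether there is nevertheless a gap depending only on $n$, and proved one for the maps in any given bounded family \cite[Introduction]{xie}. Earlier, Zhang \cite[Cor.~1.6]{zhang} had obtained a gap for abelian groups of maximal rank acting on minimal varieties. Recently K.~Xu \cite{xu} bounded the Picard numbers of smooth projective $n$-folds with numerically trivial canonical class, which yields a gap for these manifolds. In general the Picard number is unbounded, and so is the algebraic degree of $\lambda(f)$, already for rational surfaces.

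\begin{theorem}\label{thm:main}
There is an effectively computable absolute constant $A$ with the following property. Let $f$ be a dominant rational self-map of a complex projective variety $X$ of dimension $n$. Suppose that $f$ is a morphism or that $X$ is not uniruled. Then
\[\lambda(f)=1\qquad\mbox{or}\qquad\log\lambda(f)\geq\exp(-An^4).\]
\end{theorem}

\begin{remark}
The bound for $\lambda$ must depend on $n$: for a surface automorphism $g$, the map $(x_1,\dots,x_k)\mapsto(x_2,\dots,x_k,g(x_1))$ has dynamical degree $\lambda(g)^{1/k}$. A bound for $h$ independent of $n$ would imply Lehmer's conjecture, by letting companion matrices act on powers of an elliptic curve. We do not expect our bound to be sharp. We do not treat general birational maps of uniruled varieties, non-projective K\"ahler manifolds, or ground fields of positive characteristic.
\end{remark}

For these maps, Xie's question therefore has a positive answer for all dynamical degrees.

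\begin{corollary}
In Theorem~\ref{thm:main}, each $\log\lambda_i(f)$ is zero or at least $\frac1n\exp(-An^4)$. An automorphism of a complex projective manifold of dimension $n$ has entropy zero or at least $\exp(-An^4)$.
\end{corollary}
\begin{proof}
We have $\lambda_0=1$, and $\lambda_n$ is a positive integer. For $1\leq i<n$, log-concavity gives $\frac1n\log\lambda_1\leq\log\lambda_i\leq i\log\lambda_1$.
\end{proof}

Here is an outline of the proof. If $\lambda(f)$ is very close to $1$, then averaging produces a divisor which a long stretch of iterates hardly moves. We add the canonical class and rescale, to reach an ample $\QQ$-divisor $M$ on a model $Y$ whose Seshadri constant at a very general point is about $2n$. Unless $f$ preserves a fibration, the volume of $M$ is then bounded.

The denominator of $M$ is not controlled, so $Y$ need not lie in a bounded family. Our main geometric result, Theorem~\ref{thm:small}, is a substitute for boundedness: up to a bounded error, the Picard number of $Y$ equals the number of its prime divisors of very small degree. We prove it by constructing vector fields with few poles in Section~\ref{sect:fields} and then reducing modulo a prime in Section~\ref{sect:frobenius}. Applied to two nearby polarizations, it shows that $\lambda(f)$ is the spectral radius of an integer matrix of bounded size, which is impossible so close to $1$.

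The work closest to Theorem~\ref{thm:small} is \cite{xu}, which bounds cohomology through jets along the diagonal when normalized Seshadri constants are bounded below outside codimension two. Here we only control a very general point, $Y$ is singular, and $K_Y$ need not be trivial.

\section{Invariant fibrations and invariant sets of divisors.}\label{sect:prelim}
Varieties are projective, and complex except in Section~\ref{sect:frobenius}. We identify a Cartier divisor on a birational model with its pullbacks to higher models. Its \emph{trace} on another normal model is the pushforward from a common resolution. We write $D\leq D'$ if $D'-D$ is pseudo-effective and $D<D'$ if it is big. A divisor is \emph{$\QQ$-effective} if a positive multiple has a non-zero section. All constants implied by $O(\cdot)$ are absolute.

We use the minimal model program in the following form \cite{bchm}. If $X$ is smooth, $L$ is an ample $\QQ$-divisor and $K_X+L$ is big, then finitely many $(K_X+L)$-negative flips and divisorial contractions lead to a $\QQ$-factorial \emph{minimal model} $Y$ on which this divisor is nef. Its multiples have the same sections on $X$ and $Y$, and the contracted divisors are exactly those in its stable base locus. Add to $L$ a small multiple of the strict transform of an ample divisor on $Y$. The steps remain negative. So after an arbitrarily small change of $L$, the divisor $K_X+L$ becomes ample on $Y$.

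\subsection{The birational story}
To pass to generic fibers we allow maps that act on the constants, as in \cite{abboud-xie}.

\begin{definition}
A \emph{twisted map} $f$ of $X$ is given by an automorphism of the field $\CC(X)$ mapping $\CC$ onto itself. It is \emph{admissible} if it is an automorphism of the underlying scheme of some model, or if $X$ is not uniruled. A \emph{factor} of $f$ is its restriction to an invariant subfield $\CC(B)\supsetneq\CC$ which is algebraically closed in $\CC(X)$. We call $f$ \emph{primitive} if it has no factor of smaller dimension.
\end{definition}

Twisted maps preserve nefness, bigness, volumes and intersection numbers. For $H$ nef and big, the numbers $c_m=\min\{c\mid f^{m*}H\leq cH\}\geq1$ are submultiplicative. We set $\lambda(f)=\lim c_m^{1/m}$. This agrees with the previous definition by Siu's inequality \cite[Thm.~2.2.15]{lazarsfeld}, which states that
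\begin{equation}\label{eq:siu}
D\leq n\,\frac{D\cdot H^{n-1}}{H^n}\,H\qquad\mbox{for nef }D.
\end{equation}
From $f^{-m*}H\cdot H^{n-1}=H\cdot(f^{m*}H)^{n-1}$ we get $\lambda(f^{-1})\leq\lambda(f)^{n-1}$.

Let $g$ be a factor of $f$ on $B$, with $b=\dim B<n$. Extend $g$ to $\overline{\CC(B)}$ and identify this field with $\CC$. Then $f$ induces a twisted map $f_\eta$ of the geometric generic fiber. The next lemma is a twisted version of a case of the product formula \cite{dinh-nguyen}.

\begin{lemma}\label{lem:product}
We have $\lambda(f)=\max\{\lambda(g),\lambda(f_\eta)\}$. If $f$ is admissible, then so is $f_\eta$.
\end{lemma}
\begin{proof}
Choose a morphism $\pi\colon X\to B$ of smooth models and ample divisors $H$ on $X$ and $H_B$ on $B$. Restricting $f^{m*}H\leq c_mH$ to the generic fiber gives $\lambda(f_\eta)\leq\lambda(f)$. If $\pi^*H_B\leq cH$, then $\pi^*g^{m*}H_B\leq cc_mH$. Intersecting with $\pi^*H_B^{b-1}\cdot H^{n-b}$ gives $\lambda(g)\leq\lambda(f)$.

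Let $\tau>\max\{\lambda(g),\lambda(f_\eta)\}$. Fix $m$ such that $g^{m*}H_B\leq\tau^mH_B$ and $\tau^mH-f^{m*}H$ is big on the generic fiber. Then $f^{m*}H\leq\tau^mH+c'\pi^*H_B$ for some $c'>0$. By induction $f^{lm*}H\leq\tau^{lm}(H+lc'\pi^*H_B)$, so $\lambda(f)\leq\tau$.

If $X$ is not uniruled, neither is the geometric generic fiber. If $f$ is an automorphism of a model $X'$, then $f\times g$ is an automorphism of $X'\times_\CC\operatorname{Spec}\overline{\CC(B)}$ which preserves the closure of that fiber.
\end{proof}

\subsection{The divisor story}
We identify prime divisors on normal models with their valuations, and write $\Div(Y)$ for the set of those lying on $Y$. Twisted maps permute these valuations. Our use of this action follows Cantat and de Cornulier \cite{cantat-cornulier}.

\begin{definition}
A \emph{divisorial set} is a set $\cU$ of prime divisors over $X$ which differs from $\Div(Y)$ in finitely many elements, for some, hence every, normal model $Y$. Let $N(\cU)$ be the free abelian group on $\cU$ modulo the traces on $\cU$ of numerically trivial Cartier divisors on models of $X$.
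\end{definition}

If $X'$ is smooth and $\cU\subseteq\Div(X')$, then $N(\cU)$ is the quotient of $N^1(X')$ by the classes of $\Div(X')\setminus\cU$. In particular it is finitely generated. If $\cU$ is invariant under $f$, then $f^*$ is an automorphism of $N(\cU)$.

\begin{lemma}\label{lem:detect}
Let $g$ be a factor of an admissible map $f$, possibly $g=f$, with $\lambda(g)>1$. For every $g$-invariant divisorial set $\cU$, the spectral radius of $g^*$ on $N(\cU)$ is $\lambda(g)$.
\end{lemma}
\begin{proof}
For invariant divisorial sets $\cU\subseteq\cU'$, the kernel of $N(\cU')\to N(\cU)$ is generated by the finite invariant set $\cU'\setminus\cU$. So the eigenvalues other than roots of unity do not depend on $\cU$, and it suffices to treat one set. The spectral radius is always at most $\lambda(g)$, since $N(\cU)$ is generated by traces of ample classes.

There are an $f$-invariant divisorial set $\cV$ and a normal model $Y$ with $\Div(Y)\subseteq\cV$. For an automorphism take the normalization $Y$ and $\cV=\Div(Y)$. Otherwise let $X$ be smooth. Then $K_X$ is pseudo-effective \cite{bdpp}. Let $\cV$ consist of the divisors on $X$ outside the negative part of the divisorial Zariski decomposition of $K_X$ \cite[Ch.~III]{nakayama}. On a higher smooth model, all exceptional divisors belong to the negative part. Hence $\cV$ does not depend on the smooth model, and it is invariant. For $Y$ take a minimal model of $K_X+L$ with $L$ ample and sufficiently small.

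Let $\pi\colon X\dashrightarrow B$ correspond to $g$. The non-trivial restrictions to $\CC(B)$ of the valuations in $\cV$ are divisorial, and they form a $g$-invariant divisorial set $\cU$. For a Cartier divisor $D$ on a model of $B$, the trace of $\pi^*D$ on $Y$ depends only on the trace of $D$ on $\cU$. Thus, for $H$ ample on $Y$, the linear form $D\mapsto\pi^*D\cdot H^{n-1}$ factors through $N(\cU)$. If $\tau$ exceeds the spectral radius, \eqref{eq:siu} gives $\pi^*g^{m*}H_B\leq\tau^mH$ for large $m$. Intersecting with $\pi^*H_B^{b-1}\cdot H^{n-b}$ shows that $\lambda(g)\leq\tau$.
\end{proof}

\subsection{The local story}
Let $D$ be a big $\QQ$-divisor and $x$ a very general point. Let $\mathbf B_t(x)$ be the intersection of the supports of all effective $\Delta\sim_\QQ D$ with $\mult_x\Delta>t$, and let $d(t)$ be its dimension at $x$. Set
\[e(D)=\inf\{t\mid d(t)>0\},\qquad w(D)=\inf\{t\mid d(t)=n\}.\]
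These are the extreme successive minima of Ambro and Ito \cite{ambro-ito}. They are positive and homogeneous, they depend only on the section ring, and they do not decrease when a $\QQ$-effective divisor is added. Moreover
\[e(D)^n\leq\vol(D)\leq w(D)^n,\]
and for ample $D$ the number $e(D)$ is the Seshadri constant at $x$.

That a gap between such minima produces a fibration is an idea of Nakamaye \cite{nakamaye} and Hwang--Keum \cite{hwang-keum}. It rests on the differentiation argument of \cite{ekl}.

\begin{lemma}\label{lem:balanced}
Let $f$ be a primitive twisted map of a smooth variety $X$. If the trace of $f^*D$ on $X$ is $<2D$, then $\vol(D)\leq(4^{n-1}e(D))^n$.
\end{lemma}
\begin{proof}
It suffices to show that $0<d(a)<n$ implies $d(4a)>d(a)$ for rational $a$. Suppose that $d(4a)=d(a)=d$. Let $W$ be a $d$-dimensional component of $\mathbf B_{2a}(x)$ through $x$. Since $x$ is very general, $W$ is a very general fiber of an irreducible family $\cW\subseteq T\times X$ of such components, with $T\to X$ \'etale. The family contains the graph of $T\to X$, so it dominates $X$.

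A section $s$ of $mD$ with $\mult_xs>4am$ extends, locally on $T$, to a family of sections with the same property. Their derivatives along $T$ of order at most $2am$ have multiplicity $>2am$ at the marked point, so they vanish on $\cW$. As $\cW$ dominates $X$, the $T$-directions span its normal space at a general point. Hence $s$ has multiplicity $>2am$ along $W$. This shows that
\[\mathbf B_{2a}(y)\subseteq\mathbf B_{4a}(x)\qquad\mbox{for all }y\in W.\]
Now $W$ is a component of $\mathbf B_{4a}(x)$. A very general $y\in W$ lies on no other component, and it is a very general point of $X$. So $W$ is the only $d$-dimensional component of $\mathbf B_{2a}(y)$ through $y$.

Thus a very general $x$ lies on a unique such component $W_x$, and $W_y=W_x$ for very general $y\in W_x$. The rational map $x\mapsto[W_x]$ to the Hilbert scheme has an image of dimension $n-d$. The hypothesis on $f^*D$ gives $\mathbf B_a(x)\subseteq f^{-1}\mathbf B_{2a}(f(x))$ near $x$. Since $W_x\subseteq\mathbf B_a(x)$, it follows that $f(W_x)=W_{f(x)}$. So $f$ has a factor of dimension $n-d$, a contradiction.
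\end{proof}

\begin{lemma}\label{lem:jets}
Let $D$ be a $\QQ$-divisor on a normal variety which is ample, or becomes ample on a minimal model. Let $\cF$ be a foliation of rank $r$ and $0<e<e(D)$ rational. Then $\frac{r+1}{e}D-c_1(\cF)$ is $\QQ$-effective. In particular so is $K+\frac{n+1}{e}D$.
\end{lemma}
\begin{proof}
For $a$ large and divisible, the sections of $aD$ separate jets of order $ea$ at a general point \cite[Thm.~5.1.17]{lazarsfeld}. So they generically generate the sheaf of such jets along the leaves of $\cF$, and its determinant has a section. In codimension one this sheaf is filtered by $\Sym^j\cF^\vee(aD)$, $0\leq j\leq ea$. Its first Chern class divided by its rank is $aD-\frac{ea}{r+1}c_1(\cF)$.
\end{proof}

\section{Finding vector fields}\label{sect:fields}
\begin{definition}
A pair $(Y,M)$ is \emph{$V$-good} if $Y$ is a normal $\QQ$-factorial variety of dimension $n\geq2$ and $M$ is an ample $\QQ$-divisor with
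\[e(M)>n+1,\qquad M^n\leq V,\qquad K_Y<M.\]
The degree of a divisor $D$ on $Y$ is $\deg D=D\cdot M^{n-1}$.
\end{definition}

This section and the next two are devoted to the following theorem, which involves no dynamics.

\begin{theorem}\label{thm:small}
There are $\delta>0$ and $C=V^{O(n^2)}$, depending only on $n$ and $V$, such that for every $V$-good pair the set $\cS$ of prime divisors on $Y$ of degree at most $\delta$ satisfies:
\begin{enumerate}
\item $\cS$ is finite and $\bigl|\#\cS-\rho(Y)\bigr|\leq C$;
\item the span of $\cS$ has codimension at most $C$ in $N^1(Y)_\QQ$.
\end{enumerate}
\end{theorem}

\begin{assumption}
Until the end of Section~\ref{sect:count}, the pair $(Y,M)$ is $V$-good. Sheaves live on the smooth locus $U\subseteq Y$ unless stated otherwise, and $\Omega$ and $T$ are its cotangent and tangent sheaves. Slopes refer to $\deg$, and $\KK$ is the function field.
\end{assumption}

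Since $V>(n+1)^n$, any factor $n^{O(n)}$ is $V^{O(1)}$. On the blowup of a general point $x$, with exceptional divisor $E_x$, the divisor $M-E_x$ is ample. Intersecting its $(n-1)$-st power with a strict transform gives
\begin{equation}\label{eq:mult}
\mult_xD\leq\deg D\qquad\mbox{for all effective }D.
\end{equation}
The next lemma uses only that \eqref{eq:mult} holds on a dense open set. So it is valid in any characteristic.

\begin{lemma}\label{lem:sections}
If $\cA$ is torsion free and $\mu_{\max}(\cA)\leq\sigma$ with $\sigma\geq0$, then $h^0(\cA)\leq2(2\sigma+1)^n\rk\cA$.
\end{lemma}
\begin{proof}
Choose a subsheaf $\cA'$, of rank $r$, which maximizes $\nu=h^0(\cA')/r$. Set $\ell=\lfloor2\sigma\rfloor+1$ and suppose that $\nu\geq2\ell^n$. By maximality $\cA'$ is generically generated. Its sections vanishing to order $\ell$ at a general point $x$ form a space of dimension at least $\nu r-\ell^nr\geq\nu r/2$. By maximality again, they generate a subsheaf of rank at least $r/2$. Hence $\det\cA'$ has a non-zero section of multiplicity at least $\ell r/2>\deg\cA'$ at $x$. This contradicts \eqref{eq:mult}.
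\end{proof}

By Lemma~\ref{lem:jets} the divisor $K_Y+M$ is $\QQ$-effective, so $|\deg K_Y|\leq M^n$. If the maximal destabilizing subsheaf $\cF\subseteq T$ has positive slope, then the bracket $\bigwedge^2\cF\to T/\cF$ vanishes for reasons of slope. So $\cF$ is a foliation, and Lemma~\ref{lem:jets} gives $\deg\cF\leq M^n$. Therefore
\begin{equation}\label{eq:slope}
\mu_{\max}(T)\leq M^n,\qquad\mu_{\max}(\Omega)\leq(n+1)M^n.
\end{equation}

We also need an asymptotically sharp count of sections. It is a form of the Le~Potier--Simpson estimate \cite[\S3.3]{huybrechts-lehn}.

\begin{lemma}\label{lem:sharp}
Let $cM$ be Cartier, $c>0$, and let $\Lambda\subseteq H^0(\Sym^j\Omega(cM))$ generate a subsheaf of rank $r$. Set $y=c+(n+1)j$. Then
\[\dim\Lambda\leq(1+o(1))\,r\,y^nM^n/n!\qquad\mbox{as }y\to\infty.\]
\end{lemma}
\begin{proof}
Fix $h$ large and divisible, and general $H_1,\dots,H_{n-1}\in|hM|$. They cut out a smooth projective curve $\Gamma\subseteq U$. By Flenner's restriction theorem \cite{flenner} the Harder--Narasimhan filtration of $\Omega$ restricts to that of $\Omega|_\Gamma$. So $\mu_{\max}(\Omega|_\Gamma)\leq(n+1)M\cdot\Gamma$.

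Filter $\Lambda$ by the order of vanishing along $H_1$. Filter the leading coefficients by their order along $H_1\cap H_2$, and so on. The ranks generated by the graded pieces stay at most $r$, because a saturated subsheaf is a subbundle in codimension one. We end with spaces of sections of $\Sym^j\Omega((c-h|i|)M)|_\Gamma$, indexed by $i\in\NN^{n-1}$. Such a space is zero if $h|i|>y$. Otherwise its dimension is at most $r((y-h|i|)h^{n-1}M^n+1)$. Now sum over $i$.
\end{proof}

\begin{proposition}\label{prop:fields}
There are integers $c_1=V^{O(1)}$ and $k>0$ such that $\Sym^\bullet T_\KK$ is a finite module over the $\KK$-algebra generated by $H^0(\Sym^kT(c_1kM))$.
\end{proposition}
\begin{proof}
We first find symmetric differentials which span almost everything. Then, as in Bogomolov's work on holomorphic tensors \cite{bogomolov}, we apply invariant theory.

Set $\eta=(2n)^{-n}$ and $\kappa=4n(n+2)/\eta$. Let $a$ be large and divisible and $b=\kappa a$. Filter $H^0(aM)\otimes H^0(bM)$ by the order of vanishing along the diagonal of $U\times U$. The graded pieces are spaces
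\[\Lambda_j\subseteq H^0\bigl(\Sym^j\Omega((a+b)M)\bigr).\]
Let $r_j$ be the rank generated by $\Lambda_j$. Put $n_j=\rk\Sym^j\Omega$ and $J=\sum_{j\leq a}n_j$.

The sections of $aM$ separate $a$-jets at a general point. So the kernel of the jet map on $H^0(aM)\otimes\O$ has rank $h^0(aM)-J$, and it embeds in a trivial sheaf of this rank. An element vanishing to order $>a$ along the diagonal is a section of this kernel twisted by $bM$. Hence
\[\sum_{j\leq a}\dim\Lambda_j\geq J\,h^0(bM).\]
With Lemma~\ref{lem:sharp} we obtain
\[\sum_{j\leq a}r_j\geq(1-o(1))\Bigl(\frac{\kappa}{\kappa+n+2}\Bigr)^nJ\geq(1-\eta/4-o(1))J.\]
The indices $j\geq a/2$ account for at least half of $J$. So we can fix $j\in[a/2,a]$ with $r_j\geq(1-\eta)n_j$.

Let $W=\Omega_\KK\otimes\overline\KK$. View a basis of $\Lambda_j$ as a vector $\phi$ in a direct sum of copies of $\Sym^jW$, and let $0\neq v\in W$. We claim that $\phi^{\otimes2n}\otimes v^{\otimes j}$ is semistable for $\mathrm{SL}(W)$.

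Diagonalize a non-trivial one-parameter subgroup in a basis $x_1,\dots,x_n$. Scale its weights so that the least one is $-1$ and belongs to $x_1$. Then all weights are at most $n-1$. A monomial of degree $j$ in which $x_1$ has exponent at least $(1-\frac1{2n})j$ has weight at most $-j/2$. These monomials make up a proportion $(2n)^{1-n}+o(1)>\eta$ of all monomials, so one of them occurs in $\phi$. Thus our tensor has a component of weight at most $-nj+(n-1)j<0$. The Hilbert--Mumford criterion proves the claim.

Consequently there is an $\mathrm{SL}_n$-invariant polynomial $P$ over $\QQ$, of bidegree $(2nd,jd)$ for some $d>0$, with $P(\phi,v)\neq0$. With $k=jd$, the form $P(\phi,\cdot)$ is a section of
\[\Sym^kT\bigl((2+\tfrac1n)kK_Y+2nd(a+b)M\bigr).\]
Here $2nd(a+b)\leq4n(1+\kappa)k$, and $M-K_Y$ is $\QQ$-effective. Set $c_1=3+4n(1+\kappa)$. After passing to a power we get a section of $\Sym^kT(c_1kM)$ which does not vanish at $v$. Finitely many of these, raised to a common degree, have no common zero in $W\setminus\{0\}$. The Nullstellensatz completes the proof.
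\end{proof}

\section{A reduction to characteristic $p$}\label{sect:frobenius}
Fix Cartier divisors $D_1,\dots,D_\rho$ forming a basis of $N^1(Y)_\QQ$, and let $\gamma_i\in H^1(Y,\Omega_Y)$ be their Chern classes.

\begin{proposition}\label{prop:poles}
There is an effective Weil divisor $B$ on $Y$ of degree $V^{O(n)}$ such that the images of $\gamma_1,\dots,\gamma_\rho$ in $H^1(U,\Omega(B))$ span a space of dimension $V^{O(n^2)}$.
\end{proposition}

The difficulty is that $M$ is not a line bundle. In characteristic $p$ it has a replacement: for $q=p^e$, the Frobenius pushforward of a line bundle close to $qM$ has rank $q^n$ and bounded slope.

\subsection{Preliminaries}
Spread out all data over a finitely generated subring of $\CC$. On the fibers, the effective Weil divisors of bounded degree form a bounded family. The dimension in Proposition~\ref{prop:poles} is a constructible function on this family: it is the corank of the space of constant vectors which lift to $H^0(E(B))$, with $E$ as in \eqref{eq:extension} below. So it suffices to prove the proposition, with uniform bounds, for the geometric fibers over all closed points of a dense open subset of the base.

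For the rest of this section $Y$ is such a fiber, over an uncountable algebraically closed field $\Bbbk$ of characteristic $p$. After shrinking the base, the following properties persist:
\begin{itemize}
\item $Y$ is normal, $M$ is ample, and $M^n$ and $\deg K_Y$ are unchanged;
\item $M-E_x$ is ample for general $x$, so \eqref{eq:mult} and Lemma~\ref{lem:sections} hold;
\item $K_Y+M$ is $\QQ$-effective, and the conclusion of Proposition~\ref{prop:fields} holds.
\end{itemize}
Fix a large and divisible $m_0$ and an effective very ample divisor in $|m_0M|$. All multiples of $M$ below are multiples of this divisor. Let $q$ be a sufficiently large power of $p$ and $F$ the absolute $q$-th power Frobenius.

\begin{lemma}\label{lem:kill}
There is an effective divisor $D$ of degree at most $V^{O(1)}q$ such that $F_*\O(D)$ is generically generated and all $\gamma_i$ vanish in $H^1(U,\Omega\otimes F_*\O(D))$. Moreover $\mu_{\min}(\Omega)\geq-V^{O(1)}$.
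\end{lemma}
\begin{proof}
Clear the poles of the module generators in Proposition~\ref{prop:fields}. Then $\Sym^\ell T(mM)$ is generically generated whenever $m\geq c_1\ell+m_0$. For $\ell=(n+1)q-n$ the Cartier operator of affine space gives a $\mathrm{GL}_n$-equivariant surjection
\[\Sym^\ell T\longrightarrow F^*T\otimes(\det T)^{q-1},\qquad x_i^q(x_1\cdots x_n)^{q-1}\mapsto F^*x_i\otimes(x_1\wedge\dots\wedge x_n)^{q-1}.\]
As $K_Y+M$ is $\QQ$-effective, $(q-1)K_Y+m'M$ has a section for some $m'\leq2q$. So $F^*T(m_1M)$ is generically generated for some $m_1$ with $q\leq m_1\leq V^{O(1)}q$.

Choose $n$ generically independent sections. By normality they define a map on all of $Y$,
\[\alpha\colon F^*\Omega_Y\longrightarrow\O_Y(m_1M)^n,\]
which is generically an isomorphism. This shows that $\mu_{\max}(\Omega)\leq m_1V/q$, and the bound on $\mu_{\min}$ follows from $|\deg K_Y|\leq V$.

By Serre vanishing $\alpha$ kills $F^*\gamma_i$. Let $D_0$ be the divisor of $\det\alpha$. On $U$ the inclusion $F^*\Omega\subseteq F^*\Omega(D_0)$ factors through $\alpha$, so it kills $F^*\gamma_i$ too. Finally take $m_2$ between $nq$ and $2nq$. Since $M-E_x$ is ample, the sections of $m_2M$ separate $n(q-1)$-jets at $x$. Hence they generate $F_*\O(m_2M)$ at $x$. Set $D=D_0+m_2M$ and use the projection formula.
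\end{proof}

Let
\begin{equation}\label{eq:extension}
0\longrightarrow\Omega\longrightarrow E\longrightarrow\O^\rho\longrightarrow0
\end{equation}
be the extension on $U$ with class $(\gamma_1,\dots,\gamma_\rho)$. Our task is to lift a subspace of $\Bbbk^\rho$ of bounded codimension to $H^0(E(B))$.

We regard Frobenius pushforwards as subsheaves of $\KK^{1/q}$. Let $m$ be the largest multiple of $m_0$ with $3mV<q$, and put
\[H_j=H^0(jmM)^{1/q},\qquad G_j=\O(D+jmM)^{1/q},\qquad R=\dim H_1\geq(q/4V)^n.\]
By \eqref{eq:mult}, a non-zero section of $3mM$ has multiplicity less than $q$ at a general point. So $H_3$ injects into the fiber of $F_*\O(3mM)$ there. It follows that
\begin{equation}\label{eq:free}
\KK\otimes_\Bbbk H_j\longrightarrow\KK^{1/q}\quad\mbox{is injective for }j\leq3.
\end{equation}
For $j=1,2$ let $W_j=G_j\cap\KK H_j$ be the saturation of $\O\otimes H_j$ in $G_j$, and set
\[\cA_j=\Omega\otimes(G_j/W_j).\]

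\begin{lemma}\label{lem:degrees}
There is $c=V^{O(1)}$ such that every subsheaf of $G_j$ or $\cA_j$ has degree at most $cq^n$, for $j=1,2$.
\end{lemma}
\begin{proof}
The formula $c_1(F_*\O(D'))\equiv q^{n-1}(D'+\frac{q-1}2K_Y)$ gives $\deg G_j\leq V^{O(1)}q^n$. Torsion free quotients of $G_j$ have non-negative degree, since $G_j$ is generically generated. This settles $G_j$. As $\deg W_j\geq0$, we also have $\deg\cA_j\leq V^{O(1)}q^n$. A torsion free quotient of $\cA_j$ receives a generically surjective map from a sum of copies of $\Omega$. So its slope is at least $\mu_{\min}(\Omega)$, and its rank is at most $nq^n$.
\end{proof}

\subsection{Separating the variables}
Set $\sigma=3cq^n/R=V^{O(n)}$. Let $\cA_j^+\subseteq\cA_j$ be the part of the Harder--Narasimhan filtration with slopes $>\sigma$. Lemmas~\ref{lem:degrees} and~\ref{lem:sections} give
\begin{equation}\label{eq:HN}
\rk\cA_2^+\leq R/3,\qquad h^0(\cA_1/\cA_1^+)\leq2n(2\sigma+1)^nq^n\leq C_0R,
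\end{equation}
with $C_0=V^{O(n^2)}$. Multiplication by an element of $H_1$ is a homomorphism $\cA_1\to\cA_2$, so it maps $\cA_1^+$ into $\cA_2^+$.

By Lemma~\ref{lem:kill} the standard basis vectors of $\O^\rho\subseteq G_0^\rho$ lift to sections $\psi_1,\dots,\psi_\rho$ of $E\otimes G_0$. For $s=(s_i)\in H_1^\rho$ put
\[\psi_s=\sum s_i\psi_i\in H^0(E\otimes G_1).\]
Its image in $G_1^\rho$ is $s$, which lies in $W_1^\rho$. So modulo $E\otimes W_1$ it defines a section $\bar\psi_s$ of $\cA_1$. By \eqref{eq:HN} the subspace
\[\Lambda=\{s\in H_1^\rho\mid\bar\psi_s\in H^0(\cA_1^+)\}\]
has dimension at least $(\rho-C_0)R$.

For $s\in\Lambda$ let $N_s$ be the kernel of the map $\O\otimes H_1\to\cA_2^+$, $u\mapsto u\bar\psi_s$. Then
\begin{equation}\label{eq:kernel}
\rk N_s\geq2R/3,\qquad\deg N_s\geq-cq^n.
\end{equation}
By its definition, $N_s$ carries a homomorphism
\[v\colon N_s\longrightarrow E\otimes W_2\subseteq E_\KK\otimes_\Bbbk H_2,\qquad v(u)=u\psi_s.\]

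Let $Y'$ be a $\Bbbk$-variety with function field $\KK^{1/q}$. Elements of $\KK\otimes_\Bbbk H_j$ are rational functions on $Y\times Y'$. The identity $u'v(u)=uv(u')$ holds in $E_\KK\otimes_\KK\KK^{1/q}$. By \eqref{eq:free} for $j=3$ it holds on $Y\times Y'$ as well. Hence the quotient
\[\Psi_s=v(u)/u,\]
formed on $Y\times Y'$, is a rational section of the pullback of $E$ which does not depend on $u\neq0$. Its image in $\O^\rho$ is $s$, viewed as a function on $Y'$. Any two of the sheaves $N_s$ meet non-trivially by \eqref{eq:kernel}, so $\Psi_s$ is linear in $s$. For a general point $y\in Y'$ we obtain a rational section $\Psi_s(y)$ of $E$ which lifts the constant vector $s(y)\in\Bbbk^\rho$.

\begin{lemma}\label{lem:polar}
For $s\in\Lambda$ and general $y$, the polar divisor of $\Psi_s(y)$ has degree at most $\sigma$.
\end{lemma}
\begin{proof}
Let $r=\rk N_s$ and choose general points $y_1,\dots,y_r\in Y'$. Evaluation at these points embeds $N_s$ in $\O^r$. Let $Z_1$ be the divisor of the cokernel, and $Z_2$ the divisor of $W_2/(\O\otimes H_2)$. Both have degree at most $cq^n$, by \eqref{eq:kernel} and Lemma~\ref{lem:degrees}. We claim that the sum of the polar divisors of the $\Psi_s(y_i)$ is at most $Z_1+Z_2$. They all have the same degree, which is then at most $2cq^n/r\leq\sigma$.

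Let $\mathfrak o$ be the local ring of a prime divisor, and let $z_1,z_2$ be its coefficients in $Z_1,Z_2$. Let $I$ be the set of $i$ for which $\Psi_s(y_i)$ has a pole along it. Choose a linear form $\ell\colon E_{\mathfrak o}\to\mathfrak o$ such that $a_i=\ell(\Psi_s(y_i))$ has the same pole order as $\Psi_s(y_i)$ for all $i\in I$.

Evaluate at the points $y_i$, $i\in I$. The image $P$ of $N_s$ has colength at most $z_1$ in $\mathfrak o^I$. The image of $W_2$ lies in a lattice $P'\supseteq\mathfrak o^I$ such that $P'/\mathfrak o^I$ has length at most $z_2$. The equation $\ell(v(u))=\ell(\Psi_s)\,u$ says that the diagonal matrix with entries $a_i$ maps $P$ into $P'$. Its determinant therefore has a pole of order at most $z_1+z_2$, as claimed.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poles}]
The degree of the polar divisor of $\Psi_s(y)$ is constant on a dense open subset of $\Lambda\times Y'$. Fix a general $y$. Let $B$ be the polar divisor of a general member of the vector space $\{\Psi_s(y)\mid s\in\Lambda\}$. Then $\deg B\leq\sigma$, and the whole space lies in $H^0(E(B))$.

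Let $\rho'$ be the dimension of $\{s(y)\mid s\in\Lambda\}$. It equals the rank of $\Lambda$ over the function field of $Y'$. So the projection of $\Lambda\subseteq H_1^\rho$ to suitable $\rho'$ coordinates is injective. Thus $\rho'R\geq\dim\Lambda\geq(\rho-C_0)R$. The vectors $s(y)$ are relations among the $\gamma_i$ in $H^1(U,\Omega(B))$, whose span therefore has dimension at most $C_0$.
\end{proof}

\section{Counting small divisors}\label{sect:count}
We return to the complex numbers and convert Proposition~\ref{prop:poles} into statements about divisor classes. The use of logarithmic forms in part (2) below goes back to Jouanolou \cite{jouanolou}.

\begin{lemma}\label{lem:count}
Let $B$ be as in Proposition~\ref{prop:poles}, and let $\sigma=V^{O(n)}$ be the bound for its degree. There is an integer $C_1=V^{O(n^2)}$, depending only on $n$ and $V$, such that:
\begin{enumerate}
\item the components of $B$ span a subspace of codimension at most $C_1$ in $N^1(Y)_\QQ$;
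\item a reduced divisor of degree at most $\sigma+1$ has at most $\rho+C_1$ components.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $(g^i_{\alpha\beta})$ be a cocycle for $D_i$ on an affine cover of $U$. Consider the space of pairs $(a,(\omega_\alpha))$, where $a\in\CC^\rho$ and the $\omega_\alpha$ are local sections of $\Omega(B)$ with
\[\omega_\alpha-\omega_\beta=\sum a_i\,d\log g^i_{\alpha\beta}.\]
By Proposition~\ref{prop:poles} its image in $\CC^\rho$ has codimension $V^{O(n^2)}$. The forms $d\omega_\alpha$ glue to a section of $\Omega^2(2B)$, and $h^0(\Omega^2(2B))=V^{O(n^2)}$ by \eqref{eq:slope} and Lemma~\ref{lem:sections}. So for all $a$ in a subspace of codimension $V^{O(n^2)}$ the $\omega_\alpha$ can be chosen closed.

For such $a$ the class of $\sum a_iD_i$ vanishes in $H^2(U\setminus B,\CC)$. Take a log resolution $\tilde Y$ of $(Y,B)$ which is an isomorphism over $U\setminus B$. The kernel of $H^2(\tilde Y,\CC)\to H^2(U\setminus B,\CC)$ is spanned by the boundary divisors. Pushing forward to $Y$ shows that $\sum a_iD_i$ lies in the span of the components of $B$.

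(2) Let $Z=\sum Z_i$ be reduced and $\sum a_iZ_i\equiv0$. The pullback of this relation to a log resolution is the residue of a logarithmic $1$-form. Its restriction to $U$ is a section of $\Omega(Z)$ with residues $a_i$. So the space of relations has dimension at most $h^0(\Omega(Z))=V^{O(n^2)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Set $\delta=1/(2C_1+1)$. By Lemma~\ref{lem:count} the number of components of $B$ lies between $\rho-C_1$ and $\rho+C_1$. At most $\sigma/\delta$ of them are outside $\cS$. This proves (2) and the lower bound in (1).

Suppose that $2C_1+1$ elements of $\cS$ are not components of $B$. Adding them to $B_{\mathrm{red}}$ gives a reduced divisor of degree at most $\sigma+1$ with more than $\rho+C_1$ components. This contradicts Lemma~\ref{lem:count}(2). Hence $\#\cS\leq\rho+3C_1$.
\end{proof}

\section{Finding a good polarization.}\label{sect:polarization}
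Fix $n\geq2$ and set
\[V=2^n\bigl(4^{n-1}(2n+3)\bigr)^n=\exp(O(n^2)).\]
Let $\delta$ and $C=C(n)=\exp(O(n^4))$ be given by Theorem~\ref{thm:small}. We take $C(n)$ to be an increasing sequence of positive integers.

\begin{proposition}\label{prop:invariant}
Let $f$ be a primitive twisted map of an $n$-fold $X$ with
\[0<\log\lambda(f)<\frac1{14\,nC}.\]
Then there is an invariant divisorial set $\cU$ with $\rk N(\cU)\leq C$.
\end{proposition}

The proof takes three steps. Note first that $X$ is not of general type. Otherwise $f$ would preserve an ample class on the canonical model, and $\lambda(f)$ would be $1$.

\subsection*{(1) Two almost invariant divisors}
Set $N=2C+1$ and define $\epsilon$ by $\exp(\epsilon N)=5/4$. Then $\log\lambda(f)$ and $\log\lambda(f^{-1})$ are less than $\epsilon$. For $H$ ample consider the nef and big divisors
\[S_l=\sum_{|i|\leq l}\exp(-\epsilon|i|)\,f^{i*}H.\]
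For $|i|\leq N$ the divisor $\frac54S_{l+N}-f^{i*}S_l$ is nef. For large $l$ we have $S_{l+N}\leq\frac{11}{10}S_l$, since the added terms are bounded by exponentially small multiples of $H$. Fix such an $l$.

Choose a smooth model $X_1$ carrying $S_l$. Choose a smooth model $X_2$ carrying $S_{l+N}$ such that all $f^i\colon X_2\to X_1$ with $|i|\leq N$ are morphisms. For small ample classes $A_j$ on $X_j$ set
\[L_1=S_l+A_1,\qquad L_2=\tfrac54S_{l+N}+\sum_{|i|\leq N}f^{i*}A_1+A_2.\]
We can arrange that $L_j$ is an ample $\QQ$-divisor on $X_j$ and that
\begin{equation}\label{eq:L}
L_2<\tfrac32L_1,\qquad L_2-f^{i*}L_1\mbox{ is ample on }X_2\mbox{ for }|i|\leq N.
\end{equation}

\subsection*{(2) The scale}
Let $t_0=\inf\{t\geq0\mid K_{X_1}+tL_1\mbox{ is big}\}$. If $t_0>0$, choose a rational $t\in(2t_0,3t_0)$. If $t_0=0$, choose a rational $t>0$ with $\vol(K_{X_1}+tL_1)<1$. This is possible since $K_{X_1}$ is not big. These conditions and \eqref{eq:L} are open. So after a small change of $L_1$ and $L_2$, the divisor
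\[P_j=K_{X_j}+tL_j\]
becomes ample on a minimal model $Y_j$.

We claim that $e(P_1)\leq2n+2$. For $t_0=0$ this follows from $e^n\leq\vol$. For $t_0>0$ and rational $0<e<e(P_1)$, Lemma~\ref{lem:jets} shows that
\[K_{X_1}+\frac{n+1}{e+n+1}\,tL_1\]
is $\QQ$-effective. So the coefficient of $L_1$ is at least $t_0>t/3$, which gives $e<2n+2$.

Choose a rational $s>1$ with $2n+2<s\,e(P_1)<2n+3$. Let $M_j$ be the divisor on $Y_j$ induced by $sP_j$.

\begin{lemma}
The pairs $(Y_1,M_1)$ and $(Y_2,M_2)$ are $V$-good.
\end{lemma}
\begin{proof}
The divisor $sP_j-K_{X_j}=(s-1)P_j+tL_j$ is big. As $P_2-P_1$ is big, we have $e(M_2)\geq e(M_1)>n+1$.

Since $t>2t_0$, we have $K_{X_1}+\frac32tL_1<2P_1$. The trace of $f^*K_{X_1}$ on $X_1$ is $\leq K_{X_1}$, and $f^*L_1<\frac32L_1$ by \eqref{eq:L}. Thus Lemma~\ref{lem:balanced} applies to $P_1$ and gives $M_1^n\leq2^{-n}V$. Finally
\[\vol(P_2)\leq\vol(K_{X_2}+\tfrac32tL_1)=\vol(K_{X_1}+\tfrac32tL_1)\leq2^n\vol(P_1).\qedhere\]
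\end{proof}

\subsection*{(3) The invariant set}
Let $\cU_j$ be the set of prime divisors on $Y_j$ of $M_j$-degree greater than $\delta$. By Theorem~\ref{thm:small} it is a divisorial set, and $\rk N(\cU_j)\leq C$.

\begin{lemma}\label{lem:nested}
We have $f^{-i}(\cU_1)\subseteq\cU_2$ for $|i|\leq N$, and $\#(\cU_2\setminus\cU_1)\leq2C$.
\end{lemma}
\begin{proof}
For $Z\in\Div(X_j)$ consider the restricted volume of $sP_j$ along $Z$. This is the limit, over divisible $m$, of $(n-1)!\,m^{1-n}$ times the rank of the restriction of $H^0(X_j,msP_j)$ to $Z$. If $Z$ lies on $Y_j$, it equals the $M_j$-degree of $Z$, by Serre vanishing. Otherwise $Z$ is in the stable base locus and it is zero.

Let $Z\in\cU_1$. The morphism $f^i\colon X_2\to X_1$ is an isomorphism at the generic point of $Z'=f^{-i}(Z)$. By \eqref{eq:L}, the difference $P_2-f^{i*}P_1$ is the sum of an ample divisor and an effective $f^i$-exceptional one. So a multiple of it has a section which does not vanish on $Z'$. Multiplying by this section shows that the restricted volume of $sP_2$ along $Z'$ is at least that of $sP_1$ along $Z$. Hence $Z'\in\cU_2$.

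The map $X_2\dashrightarrow Y_j$ extracts no divisor and contracts exactly $\rho(X_2)-\rho(Y_j)$ of them. By Theorem~\ref{thm:small}(1), the cardinality of $\Div(X_2)\setminus\cU_j$ therefore differs from $\rho(X_2)$ by at most $C$. This holds for both $j$, which gives the second assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:invariant}]
The sets $\bigcup_{|i|\leq k}f^i(\cU_1)$, $0\leq k\leq N$, form an increasing chain between $\cU_1$ and $\cU_2$. Since $N>2C$, two consecutive terms are equal. This set $\cU$ is invariant under $f$ and $f^{-1}$, and $N(\cU)$ is a quotient of $N(\cU_2)$.
\end{proof}

\section{The gap}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $f$ has topological degree at least $2$, then $\lambda(f)\geq2^{1/n}$ by log-concavity. So suppose that $f$ is birational. A surjective endomorphism of a projective variety is finite. Hence if $f$ is a morphism, it is an automorphism of the normalization. In both cases of the theorem $f$ is therefore admissible.

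Twisted maps of curves have $\lambda=1$. For $n\geq2$ we show by induction that an admissible twisted map with
\[\log\lambda(f)<\frac1{14\,nC(n)}\]
has $\lambda(f)=1$. As $C(n)=\exp(O(n^4))$, this proves the theorem.

Let $g$ be a factor of $f$ of least dimension $b$. It is primitive, and $\lambda(g)\leq\lambda(f)$ by Lemma~\ref{lem:product}. Suppose that $\lambda(g)>1$. Then $b\geq2$. By Proposition~\ref{prop:invariant} and Lemma~\ref{lem:detect}, the number $\lambda(g)$ is the spectral radius of an integer matrix of size at most $C(b)\leq C(n)$.

By Dimitrov's theorem \cite{dimitrov}, a non-zero algebraic integer of degree $d$ which is not a root of unity has a conjugate of modulus at least $2^{1/(4d)}$. Thus $\log\lambda(g)\geq\log2/(4C(n))$, contrary to our assumption.

So $\lambda(g)=1$. If $b=n$, we are done. Otherwise Lemma~\ref{lem:product} shows that $f_\eta$ is admissible and that $\lambda(f_\eta)=\lambda(f)$. The induction hypothesis gives $\lambda(f)=1$.
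\end{proof}

\end{document}
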